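\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathsf{e}}

\begin{document}

\title{Generic Singularity Formation in the 3D Peskin Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the long-time dynamics of a closed elastic membrane in a three-dimensional Stokes flow, for data of arbitrary size. For every concave, real-analytic tension law and every genus, with the single exception of the Hookean law in genus zero, we prove that almost every smooth initial membrane becomes singular in finite or infinite time. The proof rests on an identity for the second variation which shows that all equilibria are unstable. For a class of laws close to the Hookean one we also identify the singularity. An open and dense set of data near the round sphere gives global solutions whose stretch concentrates and grows exactly linearly in time.
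\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Peskin problem is the basic continuum model behind the immersed boundary method \cite{Peskin}: an elastic structure drives a viscous fluid and is carried along by it. One reason to study it is that it may be simple enough to reveal how a fluid-structure system behaves over long times. The three-dimensional problem was formulated by Garc\'ia-Ju\'arez, Kuo, Mori and Strain \cite{GKMS}. They proved local well-posedness for general tension laws and observed that the energy is supercritical.

The central question left by that theory is whether a smooth membrane stays smooth and relaxes to an equilibrium. This is known for small perturbations of the Hookean sphere \cite{GHKMZ}. We show here that, among concave laws, the Hookean sphere is the exception. In all other cases almost every solution becomes singular.

\subsection{Description of the problem}

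The reference configuration is a closed, connected, oriented, smooth Riemannian surface $(\Sigma,\widehat g)$, with measure $\mu$ and distance $d$. In \cite{GKMS} it is the round sphere $\Sp$. The membrane is an embedding $X(\cdot,t):\Sigma\to\R^3$, whose image $\Gamma(t)$ encloses a domain $\Omega(t)$ of volume $V(X)$. Its elastic energy is
\[
E(X)=\int_\Sigma A(|\nabla X|)\,d\mu,\qquad A(\lambda)=\int_0^\lambda\mc T,\qquad \tau(\lambda):=\frac{\mc T(\lambda)}{\lambda},
\]
where $|\nabla X|$ is the Frobenius norm. We always assume that
\begin{equation}\label{law}
\mc T\text{ is real analytic on }(0,\infty),\qquad \mc T>0,\qquad \mc T'\geq0 .
\end{equation}
The Hookean law corresponds to constant $\tau$. The fluids on both sides of $\Gamma$ have viscosity one, and the membrane moves with their velocity $u$. This leads to
\begin{equation}\label{peskin}
\partial_tX=F(X):=K_X\dv\big(\tau(|\nabla X|)\nabla X\big),\qquad X(0)=X_0,
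\end{equation}
where
\[
K_Xf(x)=\int_\Sigma G(X(x)-X(y))f(y)\,d\mu(y),\qquad G(z)=\frac1{8\pi}\Big(\frac I{|z|}+\frac{z\otimes z}{|z|^3}\Big).
\]
Smooth solutions conserve volume and dissipate energy:
\begin{equation}\label{energy}
\frac{d}{dt}V(X)=0,\qquad \frac d{dt}E(X)=-D(X),\qquad D(X):=\int_{\R^3}|\nabla u|^2 .
\end{equation}
The regularity of a configuration is measured by
\[
\Theta_\gamma(X)=\|\nabla X\|_{C^\gamma}+\frac1{|X|_*},\qquad |X|_*=\inf_{x\neq y}\frac{|X(x)-X(y)|}{d(x,y)},\qquad 0<\gamma<1 .
\]
Each embedding in the little H\"older space $h^{1,\gamma}$ generates a solution on a maximal interval $[0,T_*)$. It is smooth for $t>0$ and continues as long as $\Theta_\gamma$ stays bounded (Proposition \ref{flow}).

\begin{defn}
A solution is \emph{regular} if $T_*=\infty$ and $\sup_{t\geq1}\Theta_\gamma(X(t))<\infty$ for some $\gamma\in(0,1)$. Otherwise it is \emph{singular}, and then
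\[
\limsup_{t\to T_*}\Theta_\gamma(X(t))=\infty\qquad\text{for every }\gamma\in(0,1).
\]
\end{defn}

\subsection{Main results}

Our first theorem makes no assumption on the size or symmetry of the data.

\begin{thm}\label{main1}
Assume \eqref{law} and one of the following conditions:
\begin{enumerate}
\item[(a)] $\tau'<0$ on $(0,\infty)$;
\item[(b)] $\tau'\leq0$ on $(0,\infty)$, and $\Sigma$ has positive genus.
\end{enumerate}
Then almost every smooth embedding $X_0$ generates a singular solution. More precisely, the smooth embeddings with a regular solution form a meagre subset of $C^\infty(\Sigma;\R^3)$, which is also null for every Gaussian measure with full support on this space.
\end{thm}

Condition (a) says that the material softens under strain. It holds for every concave law satisfying \eqref{law} other than the Hookean one, for example $\mc T=\lambda^q$ with $0\leq q<1$ and $\mc T=\mc T_0+\lambda$ with $\mc T_0>0$. Condition (b) covers the Hookean law on every surface of positive genus. In the remaining concave case the conclusion fails, since the Hookean sphere is asymptotically stable \cite{GHKMZ}. One also cannot replace ``almost every'' by ``every'', since the identity map of $\Sp$ is stationary for all laws.

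The equilibria of \eqref{peskin} are the solutions of $\delta E=p\,\delta V$, where the constant $p$ is the pressure jump. They need not be conformal, so they need not have constant mean curvature, and we do not classify them. Instead we show that all of them are unstable. An equilibrium is called \emph{stable} if $Q:=\delta^2E-p\,\delta^2V$ is nonnegative on the variations $\psi$ with $\delta V(\psi)=0$.

\begin{thm}\label{main2}
Let $X$ be an equilibrium, let $\lambda=|\nabla X|$, and place the origin at the centroid of $\Omega$. Let $a_1,a_2,a_3$ be an orthonormal basis of $\R^3$, and set $\psi_i=2(a_i\cdot X)X-|X|^2a_i$. Then $\delta V(\psi_i)=0$ and
\begin{equation}\label{identity}
\sum_{i=1}^3Q(\psi_i)=4\int_\Sigma\tau'(\lambda)\lambda^3|X|^2\,d\mu-3\int_\Sigma\tau(\lambda)\big|\nabla|X|^2\big|^2\,d\mu .
\end{equation}
Hence, if $\tau'\leq0$ and $X$ is stable, then $X(\Sigma)$ is a round sphere and $\tau'(\lambda)\equiv0$. Under (a) or (b) there is no stable equilibrium.
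\end{thm}

Three steps lead from here to Theorem \ref{main1}. A \L ojasiewicz--Simon inequality shows that each regular solution converges to a single equilibrium. Instability confines the orbits that stay near this equilibrium to a set of positive codimension. Finally, backward uniqueness for the adjoint linearized equation carries this constraint back to the initial time.

Theorem \ref{main1} does not decide whether $T_*$ is finite. The next result shows that $T_*=\infty$ does occur, on an open set of data, and describes the singularity.

\begin{thm}\label{main3}
Let $\Sigma=\Sp$ and $\gamma\in(0,1)$. Let $f>0$ be real analytic and integrable on $(0,\infty)$, with $f'<0$ and $(1+\lambda)f'(\lambda)$ bounded. There exist $\eps_0,\delta>0$ such that the following holds for the laws
\[
\mc T(\lambda)=\lambda\big(1+\eps f(\lambda)\big),\qquad 0<\eps\leq\eps_0 .
\]
Every $X_0$ in $U=\{X_0\in h^{1,\gamma}:\|X_0-\mathrm{id}\|_{C^{1,\gamma}}<\delta\}$ generates a global solution. For $X_0$ in an open and dense subset of $U$ there are points $x_t\in\Sp$ such that, for $t\geq1$ and $x\in\Sp$,
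\begin{equation}\label{rates}
|\nabla X(x,t)|\approx\frac{t}{1+t^2|x-x_t|^2},\qquad |X(t)|_*\approx\frac1t,\qquad E(X(t))-4\pi R^2\approx\frac1t .
\end{equation}
Here $\frac43\pi R^3=V(X_0)$, and the constants are independent of $x$ and $t$. Modulo translations, $\Gamma(t)$ converges in Hausdorff distance to a round sphere of radius $R$.
\end{thm}

One may take $f(\lambda)=(1+\lambda^2)^{-1}$. The theorem describes a material cap of radius about $1/t$ that is inflated to form the whole balloon, while the rest of the membrane is squeezed to a point. Thus an arbitrarily small softening destroys the stability of the Hookean sphere, although the shape still becomes round.

To prove Theorem \ref{main3} we compose the solution with a M\"obius map, so that it stays close to the identity. The non-Hookean part of the force then lives on a layer of width $\ell\to0$, and it is not small in any subcritical norm. The energy inequality bounds the gradient of the perturbation by a small multiple of $\ell$ in $L^2$. Maximal regularity bounds it by a small multiple of $\ell^{-\gamma}$ in $C^\gamma$. These two bounds interpolate to a small bound in the critical space $L^\infty$, uniformly in $\ell$.

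\subsection{Related results}

The analysis of the 2D problem began with \cite{LT,MRS}. It is shown in \cite{MRS} that a Hookean string converges to a circle if a quantity similar to $\Theta_\gamma$ stays bounded. Critical spaces are treated in \cite{GMS,CN,CS,GH}. In particular, the circle is stable for general tension laws \cite{GH}, in contrast with Theorem \ref{main3}. Tong and Wei \cite{TW} proved global existence under an explicit geometric condition. In three dimensions, the local theory of \cite{GKMS} was extended to $C^1$ data in \cite{CHN}, and the stability of the Hookean sphere under small Lipschitz perturbations was proved in \cite{GHKMZ}. None of these works exhibits a singular solution.

In elasticity it is known that a spherical balloon may bifurcate to a pear shape when its tension reaches a maximum \cite{HO,FX}. On a uniformly stretched sphere this tension is our $\tau$. Theorem \ref{main2} is a counterpart, for elastic membranes, of the theorem of Barbosa and do Carmo \cite{BdC} on soap bubbles. The idea of summing a second variation over conformal vector fields goes back to work on minimal submanifolds and harmonic maps \cite{LS,Xin}; see also \cite{WX} for capillary surfaces. The way in which a perturbation of the Dirichlet energy breaks its M\"obius invariance is studied for $\alpha$-harmonic maps in \cite{LMM}. Our convergence argument follows Simon \cite{Simon}, and the use of adjoint backward uniqueness to pull back stable sets follows Henry \cite{Henry}.

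\subsection{Outline}

Section \ref{sec:prelim} collects the basic estimates and the local theory on a general surface. Section \ref{sec:inst} proves Theorem \ref{main2}. Section \ref{sec:conv} shows that regular solutions converge. Theorems \ref{main1} and \ref{main3} are proved in Sections \ref{sec:generic} and \ref{sec:infinite}. Appendix \ref{app} contains a resolvent estimate.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}

We write $\|\cdot\|_\gamma$ and $\|\cdot\|_{1,\gamma}$ for the norms of $C^\gamma$ and $C^{1,\gamma}$. The spaces $h^\gamma$ and $h^{1,\gamma}$ are the closures of $C^\infty$ in these norms, and they are separable. We set $\mc O^\gamma=\{X\in h^{1,\gamma}:|X|_*>0\}$. The notation $a\approx b$ means $a\lesssim b\lesssim a$. Integrals with no domain indicated are over $\Sigma$ with respect to $\mu$.

First variations are identified with their $L^2$ gradients. In a suitably oriented orthonormal frame,
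\[
\delta E_X=-\dv(\tau\nabla X),\qquad \delta V_X=\partial_1X\wedge\partial_2X,\qquad V(X)=\frac13\int X\cdot(\partial_1X\wedge\partial_2X).
\]
The last two formulas define $\delta V$ and $V$ for arbitrary maps. Let $\mc V$ be the space of divergence-free fields in $\dot H^1(\R^3)$. For smooth $X$ we have $K_Xf=u\circ X$, where $u\in\mc V$ solves
\begin{equation}\label{weak}
\int_{\R^3}\nabla u:\nabla v=\langle f,v\circ X\rangle\qquad\text{for all }v\in\mc V .
\end{equation}
In particular $K_X\delta V_X=0$. The choice $f=-\delta E_X$ gives the fluid velocity, and \eqref{energy} follows.

\subsection{Calculus estimates}

Put $\mc N(X)P=K_X\dv P$, so that $F(X)=\mc N(X)(\tau\nabla X)$. The next lemma adapts an estimate from \cite[Section 5]{GKMS}. It is important that only the $C^1$ norm of $X$ enters.

\begin{lemma}\label{kernel}
The map $X\mapsto\mc N(X)$ is real analytic from $\{X\in C^1:|X|_*>0\}$ to the bounded operators on $C^\gamma$.
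\end{lemma}

\begin{proof}
For a kernel $g(x,y)$, and with $d=d(x,y)$, let
\[
\|g\|_\sharp=\sup_{x\neq y}\big(d|g|+d^2|\nabla_xg|+d^2|\nabla_yg|+d^3|\nabla_x\nabla_yg|\big).
\]
The Stokeslet extends holomorphically to $\{|\operatorname{Im}z|<\frac12|\operatorname{Re}z|\}$ and is homogeneous of degree $-1$. So for complex $W\in C^1$ with $\|\nabla W\|_\infty<|X|_*/4$, the kernel $G((X+W)(x)-(X+W)(y))$ is holomorphic in $W$ and uniformly bounded in $\|\cdot\|_\sharp$.

Write $P$ as a finite sum of terms $z\otimes\e$, where the $\e$ are fixed smooth vector fields and $z$ depends linearly on $P$. For smooth $z$, integration by parts gives
\[
\int g\dv(z\otimes\e)=\Big(\int g\dv\e\Big)z(x)-\int(\e_yg)(x,y)\big(z(y)-z(x)\big)\,d\mu(y).
\]
We use the right side as the definition when $z\in C^\gamma$. It suffices to bound it in $C^\gamma$ when $\|g\|_\sharp=\|z\|_\gamma=1$.

The supremum bound is immediate, and $\int g\dv\e$ is log-Lipschitz. Consider the increment of the last integral between $x$ and $x'$, with $h=d(x,x')$ small. The region $d\leq2h$ contributes $O(h^\gamma)$. The rest equals
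\[
\int_{d>2h}\big(\e_yg(x,y)-\e_yg(x',y)\big)\big(z(y)-z(x')\big)+\Big(\int_{d>2h}\e_yg(x,y)\Big)\big(z(x')-z(x)\big).
\]
The first term is bounded by $Ch\int_{d>2h}d^{\gamma-3}\lesssim h^\gamma$. The integral in the second term is $O(1)$ by the divergence theorem.
\end{proof}

\begin{lemma}\label{extension}
Let $X_*$ be a smooth embedding. The following holds uniformly for $X$ in a $C^1$ neighborhood of $X_*$. Every $v\in\mc V$ satisfies $\|v\circ X\|_{H^{1/2}}\lesssim\|\nabla v\|_{L^2}$. Conversely, every $\psi\in H^{1/2}$ with $\delta V_X(\psi)=0$ equals $v\circ X$ for some $v\in\mc V$ with $\|\nabla v\|_{L^2}\lesssim\|\psi\|_{H^{1/2}}$. In particular, for smooth $X$ in this neighborhood,
\begin{equation}\label{diss}
\|F(X)\|_{L^2}\lesssim D(X)^{1/2}\approx\min_{p\in\R}\|\delta E_X-p\,\delta V_X\|_{H^{-1/2}} .
\end{equation}
\end{lemma}

\begin{proof}
Using a tubular neighborhood, extend $X\circ X_*^{-1}$ to a diffeomorphism $\Psi$ of $\R^3$ that is $C^1$ close to the identity and equals it outside a large ball $\mc B$. The first claim is the trace theorem for $v\circ\Psi$.

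For the second, extend $\psi\circ X_*^{-1}$ to $w_0\in H^1_0(\mc B)$. Let $\mc U$ be one of the two components of $\mc B\setminus X_*(\Sigma)$. The divergence maps $H^1_0(\mc U)$ onto the functions of mean zero in $L^2(\mc U)$. The map
\[
w\mapsto\operatorname{cof}\nabla\Psi:\nabla w=\det\nabla\Psi\,\big(\dv(w\circ\Psi^{-1})\big)\circ\Psi
\]
acts between the same spaces and is close to the divergence in norm. So it has a uniformly bounded right inverse. Since $\int_{\mc U}\operatorname{cof}\nabla\Psi:\nabla w_0=\pm\delta V_X(\psi)=0$, we can correct $w_0$ in each component, without changing its trace, to obtain $w$ with $\operatorname{cof}\nabla\Psi:\nabla w=0$. Take $v=w\circ\Psi^{-1}$. Finally, \eqref{diss} follows from \eqref{weak} by duality.
\end{proof}

\subsection{Symbol of the linearization}

\begin{lemma}\label{symbol}
If $X$ is a smooth embedding, $DF(X)$ is a classical pseudodifferential operator of order one. Its principal symbol is $-km$, where $k(x,\xi)$ and $m(x,\xi)$ are symmetric positive definite, homogeneous of degrees $-1$ and $2$ in $\xi$, and smooth functions of $\nabla X(x)$ and $\xi\neq0$.
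\end{lemma}

\begin{proof}
Let $J=\nabla X(x)$ and $\lambda=|J|$. The single layer operator $K_X$ is classical of order $-1$. Its principal symbol $k$ is the Fourier transform of $y\mapsto G(Jy)$ on $\R^2$. By \cite[Section 4.2]{GKMS}, $k$ is a positive multiple of $I+n\otimes n$ for a unit vector $n=n(J,\xi)$.

The linearization of $\dv(\tau\nabla X)$ has principal symbol $-m$, where
\[
m=\tau|\xi|^2I+\frac{\mc T'-\tau}{\lambda^2}\,J\xi\otimes J\xi .
\]
Since $J$ has rank two, $|J\xi|<\lambda|\xi|$. Together with $\mc T'\geq0$, this gives $m>0$. The remaining part of $DF(X)Y$ is
\[
\int\big((Y(x)-Y(y))\cdot\nabla\big)G(X(x)-X(y))\,\dv(\tau\nabla X)(y)\,d\mu(y).
\]
The kernel $\nabla G(X(x)-X(y))$ has an expansion in homogeneous terms whose leading term is odd and of degree $-2$. Hence this part has order zero.
\end{proof}

\subsection{The semiflow}

For the round sphere, existence and smoothing are the main results of \cite{GKMS}. We need the following version on $\Sigma$.

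\begin{prop}\label{flow}
Let $\gamma\in(0,1)$.
\begin{enumerate}
\item[(i)] Each $X_0\in\mc O^\gamma$ generates a unique maximal solution $X(t)=\Phi_t(X_0)$ in $C([0,T_*);\mc O^\gamma)\cap C^1([0,T_*);h^\gamma)$. Each $\Phi_t$ is a smooth map from an open subset of $\mc O^\gamma$ to $\mc O^\gamma$.
\item[(ii)] For $t>0$, $\Phi_t$ is continuous with values in $C^\infty$. If $X_0$ is smooth, then $X\in C^1([0,T_*);C^\infty)$.
\item[(iii)] If $\Theta_\alpha(X(t))$ stays bounded as $t\to T_*$ for some $\alpha\in(0,1)$, then $T_*=\infty$, and $\nabla X(t)$ is bounded in every $C^j$ for $t\geq1$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{kernel}, $F:\mc O^\gamma\to C^\gamma$ is smooth. It takes values in $h^\gamma$ because it preserves smoothness. By Lemma \ref{sectorial}, $DF(X)$ is sectorial in $h^\beta$, with domain $h^{1,\beta}$, for all $0<\beta\leq\gamma$. For $\beta<\gamma$, $h^\gamma$ is a continuous interpolation space between these two spaces. Hence, by the theorem of Da Prato and Grisvard, $DF(X)$ has continuous maximal regularity for the pair $(h^{1,\gamma},h^\gamma)$.

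For such equations, maximal solutions exist and are unique. On compact time intervals they persist under small changes of the data and of parameters, and they depend smoothly on both in $C(h^{1,\gamma})\cap C^1(h^\gamma)$. See \cite{Angenent} and \cite[Chapter 8]{Lunardi}. This gives (i).

For (ii) we use the parameter trick of \cite{Angenent}. If the metric is replaced by $g$, the right side of \eqref{peskin} becomes
\[
F(X;g)=\mc N(X)\Big(\tau(|\nabla X|_g)\frac{d\mu_g}{d\mu}\nabla^gX\Big),
\]
which is smooth in $(X,g)$. Let $\chi_a$ be the flow of a smooth vector field $\e$. Then $X_a(t)=X(t)\circ\chi_{at}$ solves
\[
\partial_tX_a=F(X_a;\chi_{at}^*\widehat g)+a\,\e X_a,\qquad X_a(0)=X_0 .
\]
Differentiating $j$ times at $a=0$ shows that $t^j\e^jX(t)$ lies in $h^{1,\gamma}$ and depends continuously on $X_0$. As $\e$ and $j$ are arbitrary, the first claim follows. For smooth $X_0$, the same argument applied to $X(t)\circ\chi_a$ gives the second. In particular, the maximal solution does not depend on $\gamma$.

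In case (iii), the orbit is precompact in $\mc O^\beta$ modulo translations, for $\beta<\min(\alpha,\gamma)$. So some $\Phi_{t_0}$ with $0<t_0\leq1$ is defined on its closure, and (ii) gives the conclusion.
\end{proof}

\section{Instability of Equilibria}\label{sec:inst}

An equilibrium is a zero of $F$ in $\mc O^\gamma$. It is smooth by Proposition \ref{flow}. By \eqref{energy} and \eqref{diss}, the equilibria are exactly the smooth embeddings with $\delta E=p\,\delta V$ for some $p\in\R$.

\begin{proof}[Proof of Theorem \ref{main2}]
Let $v$ be a smooth vector field on $\R^3$ and let $\psi=v\circ X$. Since $V(X+t\psi)=\int_\Omega\det(I+t\nabla v)$ for small $t$,
\[
\delta V(\psi)=\int_\Omega\dv v,\qquad \delta^2V(\psi)=\int_\Omega\Big((\dv v)^2-\tr\big((\nabla v)^2\big)\Big).
\]
We also have
\[
\delta E(\psi)=\int\tau\,\nabla X:\nabla\psi,\qquad \delta^2E(\psi)=\int\Big(\tau|\nabla\psi|^2+\frac{\tau'}\lambda(\nabla X:\nabla\psi)^2\Big).
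\]
Take $v_i(z)=2(a_i\cdot z)z-|z|^2a_i$. Then
\[
\nabla v_i=2(a_i\cdot z)I+2(z\otimes a_i-a_i\otimes z),\qquad \dv v_i=6\,a_i\cdot z .
\]
The choice of origin gives $\delta V(\psi_i)=0$. The second term of $\nabla v_i$ is antisymmetric, and for $h\in\R^3$ we find
\begin{align*}
\sum_i|\nabla v_i\,h|^2&=8|z|^2|h|^2+4(z\cdot h)^2,&\sum_i(h\cdot\nabla v_i\,h)^2&=4|z|^2|h|^4,\\
\sum_i(\dv v_i)^2&=36|z|^2,&\sum_i\tr\big((\nabla v_i)^2\big)&=-4|z|^2 .
\end{align*}
Moreover $\nabla X:\nabla\psi_i=2(a_i\cdot X)\lambda^2$. Put
\[
\sigma=\sum_{\alpha=1}^2(X\cdot\partial_\alpha X)^2=\tfrac14\big|\nabla|X|^2\big|^2 .
\]
Taking $h=\partial_\alpha X$, we obtain
\begin{equation}\label{sumQ}
\sum_iQ(\psi_i)=\int\Big(\tau\,(8\lambda^2|X|^2+4\sigma)+4\tau'\lambda^3|X|^2\Big)-40\,p\int_\Omega|z|^2 .
\end{equation}
To eliminate the pressure, test $\delta E=p\,\delta V$ with $v(z)=|z|^2z$. This gives
\[
\int\tau\,(\lambda^2|X|^2+2\sigma)=5\,p\int_\Omega|z|^2 .
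\]
Substitution into \eqref{sumQ} yields $\sum_iQ(\psi_i)=\int(4\tau'\lambda^3|X|^2-12\tau\sigma)$, which is \eqref{identity}.

If $\tau'\leq0$ and $X$ is stable, both integrals in \eqref{identity} vanish. Then $|X|$ is a positive constant and $\tau'(\lambda)\equiv0$. A closed surface embedded in a round sphere is the whole sphere, so $\Sigma$ has genus zero.
\end{proof}

\begin{prop}\label{eigen}
If the equilibrium $X$ is not stable, then $DF(X)$ has a positive eigenvalue.
\end{prop}

\begin{proof}
Let $\mc H$ be the second order operator associated with $Q$. For every smooth embedding $X'$ we have $F(X')=-K_{X'}(\delta E_{X'}-p\,\delta V_{X'})$. The bracket vanishes at $X$, so $DF(X)=-K_X\mc H$.

On $\mc W=\{\psi\in H^{1/2}:\delta V(\psi)=0\}$ define
\[
\|\psi\|_K^2=\min\big\{\|\nabla v\|_{L^2}^2:v\in\mc V,\ v\circ X=\psi\big\}.
\]
By Lemma \ref{extension} this is a Hilbert norm equivalent to that of $H^{1/2}$. The solution of \eqref{weak} is orthogonal to the fields that vanish on $\Gamma$, so it is the minimal extension of its trace. Therefore $(K_Xf,\chi)_K=\langle f,\chi\rangle$ for $f\in H^{-1/2}$ and $\chi\in\mc W$.

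The principal symbol of $\mc H$ is $m>0$. By G\aa rding's inequality and the compactness of $H^1\subset H^{1/2}$, the quotient $Q(\psi)/\|\psi\|_K^2$ attains its minimum $-\kappa<0$ at some $\psi\in H^1\cap\mc W$. Then $\langle\mc H\psi,\chi\rangle=-\kappa(\psi,\chi)_K$ for all $\chi\in H^1\cap\mc W$. It follows that $\mc H\psi\in H^{-1/2}$ and $-K_X\mc H\psi=\kappa\psi$. By Lemma \ref{symbol} and elliptic regularity, $\psi$ is smooth.
\end{proof}

\section{Convergence of Regular Solutions}\label{sec:conv}

We use the following case of the \L ojasiewicz--Simon inequality \cite[Theorem 2]{FM}. Let $\mc L$ be a $C^2$ function near a critical point $w_*\in H^4\times\R$. Suppose that its $L^2$ gradient is real analytic with values in $H^2\times\R$, and that the derivative of this gradient at $w_*$ is Fredholm of index zero. Then, for some $\vartheta\in[\frac12,1)$ and all $w$ near $w_*$,
\[
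|\mc L(w)-\mc L(w_*)|^\vartheta\leq C\|\nabla\mc L(w)\|_{H^2\times\R}.
\]

\begin{prop}\label{converge}
Under \eqref{law}, every regular solution converges in $C^\infty$ to an equilibrium.
\end{prop}

\begin{proof}
By \eqref{energy} there are $t_n\to\infty$ with $D(X(t_n))\to0$. By Proposition \ref{flow}(iii), we may assume that $X(t_n)-c_n\to X_*$ in $C^\infty$, for some $c_n\in\R^3$ and some embedding $X_*$. By \eqref{diss}, $X_*$ is an equilibrium, with pressure $p_*$. It has the same volume as $X(t)$, and $\mc E(t):=E(X(t))-E(X_*)$ decreases to zero. If $\mc E$ vanishes at a finite time, the solution is stationary afterwards. So assume $\mc E>0$.

Consider $\mc L(X,p)=E(X)-p\,(V(X)-V(X_*))$ near $(X_*,p_*)$. Its gradient is
\[
\big(\delta E_X-p\,\delta V_X,\ V(X_*)-V(X)\big),
\]
which is analytic from $H^4\times\R$ to $H^2\times\R$. Its derivative at $(X_*,p_*)$ is a finite rank perturbation of $\mc H\oplus1$. Since $\mc H$ is elliptic and symmetric, this derivative is Fredholm of index zero.

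Let $p(X)$ be the minimizer in \eqref{diss}. It is continuous in $X$, and $p(X_*)=p_*$. So there is $r>0$ such that, whenever $t\geq1$ and $\|X(t)-c_n-X_*\|_{H^4}<r$,
\[
\mc E(t)^\vartheta\lesssim\|\delta E_X-p(X)\delta V_X\|_{H^2}.
\]
The function on the right is bounded in every $H^j$, uniformly in time. We interpolate between $H^{-1/2}$ and $H^j$, with $j$ large, and use \eqref{diss}. This gives $\mc E^{\vartheta'}\lesssim D^{1/2}$ for some $\vartheta'<1$. Hence
\[
\|\partial_tX\|_{L^2}\lesssim D^{1/2}\lesssim D\,\mc E^{-\vartheta'}\approx-\frac d{dt}\mc E^{1-\vartheta'} .
\]
As long as $X(t)-c_n$ stays in the ball of radius $r$ after time $t_n$, we get $\|X(t)-X(t_n)\|_{L^2}\lesssim\mc E(t_n)^{1-\vartheta'}$. By interpolation this difference is also small in $H^4$. So for large $n$ the solution never leaves the ball. It then has finite length in $L^2$, and it converges in $C^\infty$ by interpolation. The limit is a translate of $X_*$.
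\end{proof}

\section{Generic Singularity Formation}\label{sec:generic}

Fix $\gamma\in(0,1)$. In this section, norms and balls are those of $h^{1,\gamma}$ unless indicated otherwise.

\begin{lemma}\label{cone}
Let $X_*$ be an equilibrium that is not stable. There exist $T>0$, a closed ball $\mc B$ centered at $X_*$ on which $\Phi_T$ is defined, and a nonempty open cone $\mc C=-\mc C$ with the following property. The set
\[
\mc S=\{X:\Phi_{nT}(X)\in\mc B\text{ for all integers }n\geq0\}
\]
is closed, and no two of its points differ by an element of $\mc C$.
\end{lemma}

\begin{proof}
The operator $L=DF(X_*)$ is sectorial and has compact resolvent. Let $P$ be the spectral projection onto its finitely many eigenvalues with positive real part. By Proposition \ref{eigen}, $P\neq0$. For large $T$ there are $\Lambda_u>\Lambda_s\geq1$ with
\[
\|e^{TL}PW\|\geq\Lambda_u\|PW\|,\qquad\|e^{TL}(I-P)W\|\leq\Lambda_s\|(I-P)W\| .
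\]
Let $\mc C=\{W:\|PW\|>\|(I-P)W\|\}$. Given $\kappa>0$, choose $\mc B$ so that $\|D\Phi_T-e^{TL}\|\leq\kappa$ on $\mc B$. If $X,X'\in\mc B$ and $W=X-X'\in\mc C$, then $W_1=\Phi_T(X)-\Phi_T(X')$ satisfies
\[
\|PW_1\|\geq(\Lambda_u-C\kappa)\|PW\|,\qquad\|(I-P)W_1\|\leq(\Lambda_s+C\kappa)\|PW\| .
\]
For small $\kappa$, the difference therefore stays in $\mc C$ and grows geometrically while both orbits are in $\mc B$. So they cannot both stay there. The set $\mc S$ is closed because $\Phi_T$ is continuous on $\mc B$.
\end{proof}

The maps $\Phi_t$ are smoothing, and so their derivatives are not onto. The next lemma is a sufficient substitute.

\begin{lemma}\label{dense}
If $X_0$ is a smooth embedding and $0<t_1<T_*$, then $D\Phi_{t_1}(X_0)$ has dense range in $h^{1,\gamma}$.
\end{lemma}

\begin{proof}
This derivative is the solution operator of $Y'=DF(X(t))Y$. It suffices to show that this operator has dense range in $H^3$. By Proposition \ref{flow}(ii), the symbols $k$ and $m$ of Lemma \ref{symbol} are $C^1$ in $t\in[0,t_1]$.

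Choose a $C^1$ family $S(t)$ of self-adjoint operators of order zero with principal symbol $(|\xi|k)^{1/2}$. After adding a large multiple of $(1-\Delta)^{-1/2}$, it is invertible. Then $W=S^{-1}(1-\Delta)^{3/2}Y$ solves
\[
W'=-\mc A(t)W+\mc R(t)W .
\]
Here $\mc R$ has order zero, and $\mc A$ has the symmetric positive principal symbol $k^{1/2}mk^{1/2}$. Moving lower order terms into $\mc R$, we may take $\mc A$ self-adjoint and $C^1$ in $t$, with $\langle\mc Aw,w\rangle\approx\|w\|_{H^{1/2}}^2$.

In the rest of the proof, norms are those of $L^2$. Suppose that $w_0\in L^2$ is orthogonal to $W(t_1)$ for every solution $W$. Solve the adjoint equation in the reversed time $s=t_1-t$:
\[
w'=-\mc Aw+\mc R^*w,\qquad w(0)=w_0 .
\]
The solution is continuous in $L^2$ and smooth in space for $s>0$. By duality, $w(t_1)=0$. We now apply the classical Dirichlet quotient argument \cite{AN}. Where $s>0$ and $w\neq0$, let $N=\langle\mc Aw,w\rangle/\|w\|^2$. Then
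\begin{align*}
N'\|w\|^2&=\langle\mc A'w,w\rangle-2\|(\mc A-N)w\|^2+2\langle(\mc A-N)w,\mc R^*w\rangle\\
&\leq C(N+1)\|w\|^2,
\end{align*}
and $(\log\|w\|^2)'\geq-2N-C$. If $w(s_0)\neq0$ for some $s_0>0$, these inequalities keep $N$ bounded above and $\|w\|$ bounded below on $[s_0,t_1]$. This contradicts $w(t_1)=0$. Hence $w_0=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $\mc D$ be any countable dense subset of $C^\infty(\Sigma;\R^3)$. We claim that the smooth regular data are covered by countably many closed sets $\mc Z\subset h^{1,\gamma}$, each with the property
\begin{equation}\label{lines}
\mc Z\cap(\mc Z+rv)=\emptyset\quad\text{for all }r\neq0,\qquad\text{for some }v=v(\mc Z)\in\mc D .
\end{equation}

By Theorem \ref{main2}, Lemma \ref{cone} applies at every equilibrium. Since $h^{1,\gamma}$ is separable, the interiors of countably many of the resulting balls $\mc B_j$ cover all equilibria. Let $\mc S_j$ and $\mc C_j$ be the corresponding sets and cones. Fix also a countable family of closed balls whose interiors form a base of the topology.

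Let $X_0$ be smooth with a regular solution. By Proposition \ref{converge}, $\Phi_n(X_0)\in\mc S_j$ for some integers $n\geq1$ and $j$. By Lemma \ref{dense}, there is $v\in\mc D$ with $D\Phi_n(X_0)v\in\mc C_j$. By continuity, there is a ball $\mc O\ni X_0$ in our family such that $\Phi_n$ is defined on $\mc O$ and $D\Phi_n(\cdot)v$ maps $\mc O$ into a closed ball contained in $\mc C_j$. If $X$ and $X+rv$ lie in $\mc O$ and $r\neq0$, then
\[
\Phi_n(X+rv)-\Phi_n(X)=r\int_0^1D\Phi_n(X+srv)v\,ds\in\mc C_j .
\]
By Lemma \ref{cone}, the two images cannot both lie in $\mc S_j$. So the closed set $\mc Z=\mc O\cap\Phi_n^{-1}(\mc S_j)$ contains $X_0$ and satisfies \eqref{lines}. There are countably many triples $(\mc O,n,j)$, which proves the claim.

By \eqref{lines}, each $\mc Z\cap C^\infty$ is closed with empty interior in $C^\infty$. So the regular data form a meagre set.

Finally, let $\mathbb P$ be a Gaussian measure with full support. Its Cameron--Martin space is dense, and translations by elements of this space preserve null sets \cite{Bogachev}. Choose $\mc D$ inside it. If $\mathbb P(\mc Z)>0$, the sets $\mc Z+rv$, $r\in\R$, would be uncountably many disjoint sets of positive measure. This is impossible, so each $\mc Z$ is null.
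\end{proof}

\section{Infinite-time Blow-up}\label{sec:infinite}

In this section $\Sigma=\Sp$, $\tau=1+\eps f$, and $x$ also denotes the identity map. The function $f$ is bounded, and for small $\eps$ the law satisfies \eqref{law} and (a). Dividing $X$ and $t$ by $R$, we may assume that $V(X)=4\pi/3$. This replaces $f$ by $f(R\,\cdot)$, with $R\in[\frac12,2]$ for data in $U$. Until Section \ref{sec:rate}, implicit constants depend only on $f$ and $\gamma$, and are uniform in $R$ and $\eps$.

\subsection{Conformal gauges}

An orientation-preserving M\"obius map $\varphi$ of $\Sp$ has conformal factor $1/\rho$, where
\begin{equation}\label{rho}
\rho(x)=\cosh s-(x\cdot\nu)\sinh s=e^{-s}+\tfrac12|x-\nu|^2\sinh s
\end{equation}
for some $s\geq0$ and $\nu\in\Sp$. A \emph{gauge} is a pair $(\varphi,c)$ with $c\in\R^3$. Its \emph{scale} is $\ell=e^{-s/2}\in(0,1]$. In a given gauge we write
\[
Y=X\circ\varphi-c=x+Z,\qquad\theta=f(\rho|\nabla Y|).
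\]
Note that $|\nabla X|\circ\varphi=\rho|\nabla Y|$. The form $\nabla X:\nabla\psi\,d\mu$ is conformally invariant. So in a fixed gauge \eqref{peskin} becomes
\begin{equation}\label{Yeq}
\partial_tY=\mc N(Y)\big((1+\eps\theta)\nabla Y\big).
\end{equation}
With $b(\lambda)=\int_0^\lambda\sigma f(\sigma)\,d\sigma$, the excess energy is
\begin{gather*}
\mc G:=E(X)-4\pi=H(Y)-4\pi+\eps B,\\
H(Y)=\frac12\int|\nabla Y|^2,\qquad B=\int\rho^{-2}\,b(\rho|\nabla Y|).
\end{gather*}

\begin{lemma}\label{layer}
If $1\leq|\nabla Y|\leq2$, then
\[
B\approx\ell^2,\qquad\int\theta\approx\ell^2,\qquad\|\theta\|_{L^2}\lesssim\ell,\qquad\|\theta\|_\gamma\lesssim\ell^{-\gamma}+\|Z\|_{1,\gamma}.
\]
Moreover $\int\theta\,(1-x\cdot\nu)=o(\ell^2)$ as $\ell\to0$, uniformly in $Y$.
\end{lemma}

\begin{proof}
Since $x\cdot\nu$ is uniformly distributed on $[-1,1]$,
\[
\int h(\rho)\,d\mu=\frac{2\pi}{\sinh s}\int_{e^{-s}}^{e^s}h(\sigma)\,d\sigma .
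\]
If $h$ is positive, continuous and integrable on $(0,\infty)$, this is comparable to $e^{-s}=\ell^2$ for all $s$. Both $f$ and $\sigma^{-2}b(\sigma)$ are such functions, the second by Fubini's theorem. As $f$ and $b$ are monotone, the first two estimates follow. The third follows because $\theta$ is bounded.

Next, $1-x\cdot\nu\leq\rho/\sinh s$ and $\theta\leq f(\rho)$. Hence $\int\theta(1-x\cdot\nu)\leq2\pi b(e^s)/\sinh^2s$. This is $o(e^{-s})$, since $b(\sigma)/\sigma\to0$ at infinity by dominated convergence.

Finally, \eqref{rho} gives $|\nabla\rho|^2\leq2\rho\sinh s\leq\ell^{-2}\rho$. For $a\in[1,2]$, the hypothesis on $f'$ then gives $|\nabla f(a\rho)|\lesssim\ell^{-1}$ and $|\partial_af(a\rho)|\lesssim1$. These imply the H\"older bound.
\end{proof}

Let $\mc K$ be the nine-dimensional space spanned by the fields $a$, $a\wedge x$ and $(a\cdot x)x$, with $a\in\R^3$. It is the tangent space at $x$ to the family of translated M\"obius maps. Let $\Pi$ be the $L^2$ projection onto $\mc K$. A gauge is \emph{balanced} if $\Pi Z=0$.

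\begin{lemma}\label{balance}
If $\|Z\|_{L^2}$ is small, there is a balanced gauge with scale $\ell'$ and perturbation $Z'$ such that
\[
|\log(\ell'/\ell)|\lesssim\|\Pi Z\|_{L^2},\qquad\|Z'\|\leq2\|Z\|+C\|\Pi Z\|_{L^2},
\]
where $\|\cdot\|$ is the norm of $C^1$ or of $C^{1,\gamma}$.
\end{lemma}

\begin{proof}
Replacing $(\varphi,c)$ by $(\varphi\circ\chi,c+c')$ gives $Z'=(\chi-x-c')+Z\circ\chi$. The map $(\chi,c')\mapsto\Pi(\chi-x-c')$ is a local diffeomorphism near $(\mathrm{id},0)$. After a change of variables, $\chi\mapsto\Pi(Z\circ\chi)$ is seen to be smooth, with $C^2$ norm $O(\|Z\|_{L^2})$. By the inverse function theorem, $\Pi Z'=0$ has a solution within $C\|\Pi Z\|_{L^2}$ of $(\mathrm{id},0)$. The estimates follow from the chain rule, since $\ell^{-2}$ is the maximum of the conformal factor.
\end{proof}

\subsection{Energy and dissipation}

The functional $H-2V$ is a cubic polynomial with a critical point at $x$. Let $Q_0$ be its second variation there. Then
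\begin{equation}\label{cubic}
(H-2V)(x+Z)=(H-2V)(x)+\tfrac12Q_0(Z)-2V(Z).
\end{equation}
By the symmetries of $H-2V$, we have $Q_0(\cdot,\zeta)=0$ for $\zeta\in\mc K$. By \cite[Theorem 1.5]{LZ} with $n=3$, $Q_0(Z)\gtrsim\|Z\|_{H^1}^2$ when $Z$ is orthogonal to $\mc K$ and to $x$.

Suppose that $V(x+Z)=V(x)$ and that $\|Z\|_{C^1}$ is small. Expanding $V$ gives $\int Z\cdot x=O(\|Z\|_{H^1}^2)$, and hence
\begin{equation}\label{coercive}
Q_0(Z)\geq c\|Z\|_{H^1}^2-C\|\Pi Z\|_{L^2}^2 .
\end{equation}

\begin{lemma}\label{ED}
There exist $\eta_0,\ell_0,C_1>0$ such that the following holds for small $\eps$. If $V(X)=4\pi/3$ and $\|Z\|_{C^1}\leq\eta_0$, then
\begin{equation}\label{ED1}
\eps\ell^2\lesssim\mc G\lesssim\|Z\|_{H^1}^2+\eps\ell^2,\qquad\|Z\|_{H^1}^2\lesssim\mc G+\|\Pi Z\|_{L^2}^2 .
\end{equation}
If moreover $X$ is smooth and the gauge is balanced, then
\begin{equation}\label{ED2}
\mc G\leq C_1(D+\eps\ell^2),\qquad\text{and}\qquad\mc G^2\lesssim D\ \text{ when }\ell\leq\ell_0 .
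\end{equation}
\end{lemma}

\begin{proof}
Write $z=\|Z\|_{H^1}$. The Dirichlet energy dominates the area, so the isoperimetric inequality gives $H(Y)\geq4\pi$. By \eqref{cubic}, $H(Y)-4\pi=\frac12Q_0(Z)+O(\eta_0z^2)$. Now \eqref{ED1} follows from \eqref{coercive} and Lemma \ref{layer}.

For \eqref{ED2}, let $\delta V_Y(\psi)=0$. By \eqref{weak} and Lemma \ref{extension} with $X_*=x$,
\[
\int(1+\eps\theta)\nabla Y:\nabla\psi\lesssim D^{1/2}\|\psi\|_{H^1}.
\]
We subtract $2\delta V_Y(\psi)=0$ from the left side and use the derivative of \eqref{cubic}. This gives
\begin{equation}\label{test}
Q_0(Z,\psi)+\eps\int\theta\,\nabla Y:\nabla\psi\leq CD^{1/2}\|\psi\|_{H^1}+C\|\psi\|_\infty z^2 .
\end{equation}
We apply this to $\psi=\zeta-\beta Y$ with $\beta=\delta V_Y(\zeta)/4\pi$, for two choices of $\zeta$. These variations are allowed because $\delta V_Y(Y)=3V(Y)=4\pi$.

First take $\zeta=Z$. Then $\beta=O(z^2)$, $\|\psi\|_\infty\lesssim\eta_0$ and $\|\psi\|_{H^1}\lesssim z$. By \eqref{coercive} and $\|\theta\|_{L^2}\lesssim\ell$, inequality \eqref{test} gives $cz^2\leq C(D^{1/2}+\eps\ell)z+C\eta_0z^2$. For small $\eta_0$ we get
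\begin{equation}\label{zD}
z^2\lesssim D+\eps^2\ell^2 .
\end{equation}
With \eqref{ED1}, this proves the first part of \eqref{ED2}.

Next take $\zeta=(x\cdot\nu)x\in\mc K$. Since $\delta V_x(\zeta)=0$, we have $\beta=O(z)$. Thus $Q_0(Z,\psi)=-\beta Q_0(Z,Y)=O(z^2)$. Also $\nabla Y:\nabla\psi=2\,x\cdot\nu+O(\eta_0)$. If $\eta_0$ and $\ell_0$ are small and $\ell\leq\ell_0$, Lemma \ref{layer} gives $\int\theta\,\nabla Y:\nabla\psi\gtrsim\ell^2$. So \eqref{test} and \eqref{zD} yield
\[
\eps\ell^2\lesssim D^{1/2}+z^2\lesssim D^{1/2}+D+\eps^2\ell^2 .
\]
For small $\eps$ the last term is absorbed, and therefore $\mc G\lesssim D^{1/2}+D$. Since $\mc G\lesssim1$, this implies $\mc G^2\lesssim D$.
\end{proof}

\subsection{Global existence}

Given $M\geq1$ and $\eta>0$, we call $X\in\mc O^\gamma$ \emph{admissible} if $V(X)=4\pi/3$ and $X$ has a balanced gauge in which
\begin{equation}\label{adm}
\|Z\|_{C^1}\leq\eta_0,\qquad\mc G\leq\eta^2\ell^2,\qquad\|Z\|_{1,\gamma}\leq M\eta\,\ell^{-\gamma}.
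\end{equation}
Averaging over balls of radius $\ell$ gives the interpolation inequality
\begin{equation}\label{interp}
\|Z\|_{C^1}\lesssim\ell^{-1}\|Z\|_{H^1}+\ell^\gamma\|Z\|_{1,\gamma}.
\end{equation}
By \eqref{ED1}, an admissible configuration therefore satisfies $\|Z\|_{C^1}\lesssim M\eta$.

\begin{prop}\label{step}
There exist $T,M\geq1$ and $\eta,\eps_0>0$ such that the following holds for $\eps\leq\eps_0$. If $X(0)$ is admissible with scale $\ell$, the solution exists on $[0,T]$. Each $X(t)$, $t\in[0,T]$, has a balanced gauge with $\|Z\|_{C^1}\leq\eta_0$ and $\|Z\|_{1,\gamma}\lesssim\ell^{-\gamma}$, whose scale satisfies
\begin{equation}\label{drift}
|\log(\ell(t)/\ell)|\leq C\sqrt T\,\big(\mc G(0)-\mc G(t)\big)^{1/2}\leq\tfrac1{10}.
\end{equation}
In this gauge, $X(T)$ is admissible.
\end{prop}

\begin{proof}
The constants are chosen in the order $\eta_1,T,M,\eta,\eps_0$, with $\eps_0\leq\eta$. Here $\eta_1\leq\eta_0$ is an auxiliary constant. Keep the initial gauge fixed, and let $[0,t_1)\subset[0,T)$ be the maximal interval on which the solution exists with $\|Z\|_{C^1}<\eta_1$. It is nonempty if $M\eta\ll\eta_1$.

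\smallskip
\noindent\underline{$H^1$ estimate.} By Lemma \ref{extension}, $\|\partial_tZ\|_{L^2}\lesssim D^{1/2}$. As $\Pi Z(0)=0$ and $\mc G'=-D$,
\begin{equation}\label{PiZ}
\|\Pi Z(t)\|_{L^2}\lesssim\sqrt T\,\big(\mc G(0)-\mc G(t)\big)^{1/2}\leq\sqrt T\,\eta\ell .
\end{equation}
Then \eqref{ED1} gives
\begin{equation}\label{H1}
\|Z(t)\|_{H^1}\lesssim\sqrt T\,\eta\ell .
\end{equation}

\noindent\underline{H\"older estimate.} Let $F_0(Y)=\mc N(Y)\nabla Y$ be the Hookean vector field. It vanishes at $x$. Let $L_0=DF_0(x)$. Then
\[
F_0(Y)-L_0Z=\big(\mc N(Y)-\mc N(x)-D\mc N(x)Z\big)\nabla x+\big(\mc N(Y)-\mc N(x)\big)\nabla Z .
\]
By Lemma \ref{kernel}, this is bounded in $C^\gamma$ by $C\|Z\|_{C^1}\|Z\|_{1,\gamma}$. Fix $\omega$ so that the spectrum of $L_0-\omega$ lies in $\{\operatorname{Re}z<-2\}$, and write \eqref{Yeq} as
\[
\partial_tZ=(L_0-\omega)Z+h,\qquad h=\omega Z+\big(F_0(Y)-L_0Z\big)+\eps\mc N(Y)(\theta\nabla Y).
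\]
Maximal regularity and exponential decay of the semigroup give $C_0\geq1$, independent of $t$, with
\[
\|Z(t)\|_{1,\gamma}\leq C_0e^{-t}\|Z(0)\|_{1,\gamma}+C_0\sup_{[0,t]}\|h\|_\gamma .
\]
We interpolate $\omega Z$ between $L^2$ and $C^{1,\gamma}$, and use \eqref{H1} and Lemma \ref{layer}. For any $\kappa>0$ this gives
\[
\|h\|_\gamma\leq(\kappa+C\eta_1+C\eps)\|Z\|_{1,\gamma}+C_\kappa\sqrt T\,\eta\ell+C\eps\ell^{-\gamma}.
\]
Choose $\kappa$ and $\eta_1$, and restrict $\eps$, so that $C_0(\kappa+C\eta_1+C\eps)\leq1/(32C_0)$. Absorbing the top order term, we first find
\[
\sup_{[0,t]}\|Z\|_{1,\gamma}\leq2C_0\|Z(0)\|_{1,\gamma}+C\sqrt T\,\eta\ell^{-\gamma}.
\]
Inserting this back, we obtain
\begin{equation}\label{holder}
\|Z(t)\|_{1,\gamma}\leq\Big(\big(C_0e^{-t}+\tfrac1{16}\big)M+C\sqrt T\Big)\eta\,\ell^{-\gamma},
\end{equation}
with $C$ independent of $T$, $M$ and $\eta$.

By \eqref{interp}, \eqref{H1} and \eqref{holder}, $\|Z(t)\|_{C^1}\lesssim(M+\sqrt T)\eta$. For small $\eta$ this is less than $\eta_1/2$. Together with Proposition \ref{flow}(iii), this shows that the solution exists on $[0,T]$ and that all these bounds hold there. Lemma \ref{balance} and \eqref{PiZ} now provide the balanced gauges and \eqref{drift}, after decreasing $\eta$.

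\smallskip
\noindent\underline{Admissibility at time $T$.} Choose $T$ with $C_0e^{-T}\leq\frac1{16}$ and $e^{-T/C_1}\leq\frac14$. By \eqref{holder} and Lemma \ref{balance}, the balanced perturbation at time $T$ has $C^{1,\gamma}$ norm at most $(M/4+C\sqrt T)\eta\ell^{-\gamma}$. For $M\geq4C\sqrt T$ this is at most $\frac12M\eta\ell^{-\gamma}\leq M\eta\,\ell(T)^{-\gamma}$.

Finally, \eqref{ED2} in the balanced gauge at time $t>0$ gives $\mc G'\leq-\mc G/C_1+2\eps\ell^2$. If $8C_1\eps_0\leq\eta^2$, we conclude that
\[
\mc G(T)\leq e^{-T/C_1}\eta^2\ell^2+2C_1\eps\ell^2\leq\tfrac12\eta^2\ell^2\leq\eta^2\ell(T)^2 .\qedhere
\]
\end{proof}

\subsection{The blow-up rate}\label{sec:rate}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $X_0\in U$, normalized to have volume $4\pi/3$. Lemma \ref{balance} gives a balanced gauge with $\ell=1+O(\delta)$ and $\|Z\|_{1,\gamma}\lesssim\delta$. By \eqref{ED1}, $\mc G\lesssim\delta^2+\eps$. So $X_0$ is admissible if $\delta\ll\eta$ and $\eps_0\ll\eta^2$. Iterating Proposition \ref{step}, we obtain a global solution and balanced gauges with
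\begin{equation}\label{global}
\|Z\|_{C^1}\leq\eta_0,\qquad\|Z\|_{1,\gamma}\lesssim\ell(t)^{-\gamma},\qquad c\,\eps\,\ell(t)^2\leq\mc G(t)\leq2\eta^2\ell(t)^2 .
\end{equation}

Let $U'$ be the set of data in $U$ for which $\mc G(t_0)<c\,\eps\ell_0^2$ at some time $t_0$. It is open by continuous dependence. If $X_0\in U\setminus U'$, then \eqref{global} bounds $\ell(t)$ from below. The M\"obius maps then stay in a compact set, and the solution is regular. By Theorem \ref{main1}, $U'$ is dense in $U$.

Let $X_0\in U'$. From now on constants may depend on $\eps$ and $X_0$. Since $\mc G$ decreases, $\ell(t)\leq\ell_0$ for $t\geq t_0$. Then \eqref{ED2} gives $\mc G'\leq-c\,\mc G^2$, so
\[
\ell(t)^2\approx\mc G(t)\lesssim1/t .
\]

For the reverse inequality, let $\ell_n=\ell(nT)$ and $\mc G_n=\mc G(nT)$. For large $n$, let $j<n$ be the last index with $\ell_j\geq2\ell_n$. By \eqref{drift}, $\ell_j\leq3\ell_n$. Summing \eqref{drift} and using the Cauchy--Schwarz inequality,
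\[
\log2\lesssim\sum_{i=j}^{n-1}(\mc G_i-\mc G_{i+1})^{1/2}\leq(n\,\mc G_j)^{1/2}\lesssim\sqrt n\,\ell_n .
\]
Hence $e^{-s}=\ell(t)^2\approx\mc G(t)\approx1/t$ for $t\geq1$.

It remains to return to $X=c+Y\circ\varphi^{-1}$. The map $Y$ is uniformly bi-Lipschitz. The conformal factor of $\varphi^{-1}$ is
\[
w(x)=\big(e^{-s}+\tfrac12|x-x_t|^2\sinh s\big)^{-1}
\]
for some $x_t\in\Sp$, and $|\varphi^{-1}(x)-\varphi^{-1}(y)|=\sqrt{w(x)w(y)}\,|x-y|$. So $|\nabla X|\approx w$ and $|X|_*\approx\min w=e^{-s}$. This proves \eqref{rates}. Finally, $\|Z\|_{L^2}\to0$ by \eqref{ED1}, while $Z$ is bounded in $C^1$. So $Z\to0$ uniformly, which gives the convergence of the shape.
\end{proof}

\appendix

\section{Resolvent Estimates}\label{app}

For the round sphere, the following lemma is proved in \cite[Section 7]{GKMS}. We give an argument valid on any $\Sigma$, using the standard symbol calculus in H\"older spaces \cite{Taylor}.

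\begin{lemma}\label{sectorial}
For $X\in\mc O^\gamma$, the operator $DF(X)$ with domain $h^{1,\gamma}$ is sectorial in $h^\gamma$.
\end{lemma}

\begin{proof}
First let $X'$ be a smooth embedding, and let $L'=DF(X')$. We work in a fixed finite atlas. Let $a$ be the symbol $km$ of Lemma \ref{symbol}, cut off near $\xi=0$. The eigenvalues of $km$ are positive and comparable to $|\xi|$. So for $\operatorname{Re}z\geq1$ the symbol $r_z=(z+a)^{-1}$ satisfies
\[
|\partial_x^\beta\partial_\xi^\alpha r_z|\leq C_{\alpha\beta}\,(|z|+|\xi|)^{-1}(1+|\xi|)^{-|\alpha|}.
\]
The constants $C_{\alpha0}$ depend on $X'$ only through bounds for $\|\nabla X'\|_\infty$ and $|X'|_*^{-1}$.

By the composition formula, $(z-L')\operatorname{Op}(r_z)-I$ and $\operatorname{Op}(r_z)(z-L')-I$ are operators of order zero with seminorms $O(|z|^{-1})$. Hence $z-L':h^{1,\gamma}\to h^\gamma$ is invertible for large $|z|$, with inverse $\operatorname{Op}(r_z)(I+O(|z|^{-1}))$.

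Split $r_z=r_z^\sharp+r_z^\flat$, where $r_z^\sharp$ is the paradifferential smoothing of $r_z$ in $x$. The norm of $\operatorname{Op}(r_z^\sharp):C^\gamma\to C^{1,\gamma}$ is controlled by finitely many of the $C_{\alpha0}$. The symbol $r_z^\flat$ has order $-\infty$ and seminorms $O(|z|^{-1})$, because $|z|r_z$ is bounded in $S^0_{1,0}$. Consequently there is $\omega=\omega(X')$ such that
\[
\|(z-L')^{-1}\|_{h^\gamma\to h^{1,\gamma}}\leq C_*\qquad\text{for }\operatorname{Re}z\geq\omega,
\]
where $C_*$ depends only on $\Sigma$, $\gamma$, $\mc T$ and bounds for $\|\nabla X'\|_\infty$ and $|X'|_*^{-1}$.

Now let $X\in\mc O^\gamma$. One constant $C_*$ serves for all smooth $X'$ near $X$. By Lemma \ref{kernel} we can choose such an $X'$ with $\|DF(X)-L'\|_{h^{1,\gamma}\to h^\gamma}\leq1/(2C_*)$. A Neumann series gives $\|(z-DF(X))^{-1}\|_{h^\gamma\to h^{1,\gamma}}\leq2C_*$ for $\operatorname{Re}z\geq\omega$. The identity $z(z-L)^{-1}=I+L(z-L)^{-1}$, with $L=DF(X)$, then bounds the resolvent on $h^\gamma$ by $C/|z|$ in this half-plane. This implies sectoriality \cite[Proposition 2.1.11]{Lunardi}.
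\end{proof}

\end{document}
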